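\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Fn}{F^{\rm n}}
\newcommand{\Ff}{F^{\rm f}}
\newcommand{\Fb}{F^{\flat}}

\begin{document}

\title{Cyclotron motion in a Coulomb plasma and\\ exponentially slow equipartition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the total cyclotron energy of a strongly magnetised
one-component plasma is, after a small correction, conserved over times
$\exp(c\,\Omega^{2/5})$, where $\Omega$ is the cyclotron frequency. This is
the many-particle adiabatic invariant predicted by O'Neil and Hjorth in 1985,
with their exponent. The result concerns Newton's equations with the full
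three-dimensional Coulomb interaction. It holds on the scale of thermal
fluctuations, at every temperature and density, and uniformly in the number
$N$ of particles.

We deduce that a temperature anisotropy persists over such times in linear
response, for every $N$. For $N\le\exp(c\,\Omega^{2/5})$ we also construct
states with arbitrary perpendicular and parallel temperatures which are almost
stationary over such times.
\end{abstract}

\section{Introduction}

In a strong magnetic field, the motions of a plasma along and across the field
can have different temperatures for a very long time. O'Neil and Hjorth
\cite{oneil,oh} attributed this to an adiabatic invariant of the whole plasma:
the particles share one cyclotron frequency $\Omega$, so they trade cyclotron
energy freely while the total hardly changes. Averaging over isolated binary
collisions gives an equipartition rate of the form $\exp(-C\Omega^{2/5})$, up
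to a power of $\Omega$ \cite{oh,glinsky}. The prediction agrees with experiment
\cite{beck} and was extended to strongly correlated plasmas in \cite{dubin}. To
our knowledge, no such bound has been derived from the equations of motion of a
large plasma.

In this paper we derive one by exponentially accurate normal form theory
\cite{neishtadt,bgg}, which was applied to a single charge in \cite{bs}. Our
starting point is the work of Cotter and Reich \cite{cr} on fluid particles in
a rotating frame. There the kinetic energy generates a periodic flow for a
non-canonical Poisson bracket, so that any number of particles can be averaged
as a system with one fast phase; the underlying observation goes back to
\cite{bgg}. The Lorentz force has the same structure as the Coriolis force.
However, \cite{cr} concerns a fixed number of particles with a smooth
interaction. In a plasma, energy conservation allows a single collision to have
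energy of order $N$ and duration $N^{-3/2}$, so averaging along all
trajectories would require $\Omega\gg N^{3/2}$. Estimates which survive the
thermodynamic limit are known for lattices. Carati and Maiocchi \cite{cm}
constructed an exponentially accurate invariant for the Klein--Gordon chain, in
the mean square sense that we adopt here; see also \cite{gpp,maiocchi}, and
\cite{adhh,gallone} for quantum lattices. The proof in \cite{cm} uses the
finite range of the interaction and the decay of correlations. Neither is at
our disposal, and the plasma may even be crystalline. We replace them by an
integration by parts in the Gibbs measure and a second use of the normal form,
which shows that the invariant barely couples to long plasma waves.

Section \ref{model} introduces the model and gives a normal form whose
constants do not depend on $N$. Section \ref{twotemp} uses it to construct
long-lived two-temperature states (theorem \ref{thmB}). Section \ref{limit}
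treats arbitrary $N$ (theorem \ref{thmA}), and section \ref{summary} lists what
remains open. An estimate of the electrostatic potential is proved in the
appendix.

\section{A model system}\label{model}

Consider $N\ge2$ equal charges in the torus $\T=(\mathbb R/L\mathbb Z)^3$, with
a neutralising background and a uniform magnetic field. We choose units in
which the mass, the charge and the density are one, so that $L^3=N$. The
equations of motion are
\begin{equation}\label{eom}
\dot x_i=v_i,\qquad \dot v_i=\Omega Jv_i+F_i,\qquad
F_i=-\nabla_{x_i}U,\qquad U=\sum_{i<j}g(x_i-x_j),
\end{equation}
where $J(v^1,v^2,v^3)=(v^2,-v^1,0)$, and $g$ is the solution of
$-\Delta g=4\pi(\delta_0-L^{-3})$ with mean zero. For $x\in\T$ we write $|x|$
for the distance to the origin. We put $v^\perp=(v^1,v^2,0)$ and
$v^\parallel=v^3$.

\subsection{Hamiltonian formulation and thermal states}

Equations (\ref{eom}) are Hamiltonian for the bracket
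\[
\{A,B\}=\sum_i\big(\nabla_{x_i}A\cdot\nabla_{v_i}B-\nabla_{v_i}A\cdot\nabla_{x_i}B
+\Omega\,\nabla_{v_i}A\cdot J\nabla_{v_i}B\big)
\]
and the energy
\[
H=K+K_\parallel+U,\qquad K=\frac12\sum_i|v_i^\perp|^2,\qquad
K_\parallel=\frac12\sum_i(v_i^\parallel)^2 .
\]
Energy conservation excludes collisions, so the flow is global. It preserves
Lebesgue measure. The flow of the cyclotron energy $K$ has period
$\tau=2\pi/\Omega$. It rotates each $v_i^\perp$, and it fixes $v_i^\parallel$
and the guiding centres $X_i=x_i+Jv_i/\Omega$.

The two-temperature Gibbs state is the probability measure
\[
\mu_{\beta_\perp,\beta}\propto e^{-\beta_\perp K-\beta(K_\parallel+U)}\,dx\,dv .
\]
In this state $T_\perp=K/N$ and $T_\parallel=2K_\parallel/N$ have means
$1/\beta_\perp$ and $1/\beta$. The equilibrium state $\mu=\mu_{\beta,\beta}$ is
invariant. We ask two questions.
\begin{enumerate}
\item Can $T_\perp\ne T_\parallel$ persist for a time $\exp(c\Omega^{2/5})$
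when $N$ is far larger than any power of $\Omega$?
\item Is there an adiabatic invariant whose accuracy does not depend on $N$ at
all, although every particle feels every other?
\end{enumerate}

Throughout, $\Omega$ is sufficiently large. This threshold, the constants
$c,C>0$, and the constants implied by $\lesssim$ may depend on $\beta$ and
$\beta_\perp$, but never on $N$. We set
\[
E=\Omega^{2/5}.
\]
A collision of energy $E$ has size $E^{-1}$ and duration $E^{-3/2}$. Its
probability $e^{-\beta E}$ and its adiabatic error $\exp(-c\Omega E^{-3/2})$
balance for this choice of $E$.

\subsection{Exponentially accurate normal forms}

In this subsection $U$ is replaced by a general real potential $V(x,\lambda)$,
which depends on finitely many parameters $\lambda_k$. Brackets are taken at
fixed $\lambda$, and $\ell^p$ norms are taken over the particles and the
parameters. Besides the invariant $K+\psi$, we construct vectors $f_i$ which
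refine the Larmor radii $-Jv_i/\Omega$. They are needed in section
\ref{limit}.

\begin{theorem}\label{nf}
Fix $A\ge1$ and $0<\rho\le1$. Let $(x^0,v^0,\lambda^0)$ be a real point with
$|v_i^0|^2\le AE$ for all $i$. Suppose that $V$ is holomorphic on the complex
set $E|x_i-x_i^0|<\rho$, $|\lambda_k-\lambda_k^0|<\rho$, and satisfies there
\[
|\nabla_{x_i}V|\le AE^2,\qquad |\partial_{\lambda_k}V|\le AE
\qquad\text{for all }i,k.
\]
Then there are real analytic functions $\psi$ and $f_i\in\mathbb R^3$ near this
point, with the following properties at the point. The constants depend only on
$A$ and $\rho$.
\begin{enumerate}
\item[(a)] $|\psi|\lesssim E^{-1/2}\sum_i(1+|v_i^\perp|)$, and
\[
|\nabla_{x_i}\psi|\lesssim E^{3/2},\qquad
|\nabla_{v_i}\psi|\lesssim E^{-1/2},\qquad
|\partial_{\lambda_k}\psi|\lesssim E^{1/2}.
\]
\item[(b)] The function $r=\{K+\psi,H\}$ satisfies
$|r|+|\nabla r|_{\ell^1}\le Ne^{-cE}$, and
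\[
|\{f_i,H\}-\nabla_{v_i}(K+\psi)|\le e^{-cE}.
\]
\item[(c)] $|f_i|\lesssim1$. The Hessian of $\psi$ and the Jacobian of $(f_i)$
have norm at most $\Omega^C$ on $\ell^p$, for $1\le p\le\infty$.
\item[(d)] If $V(\cdot,\lambda)$ does not depend on $x_j$, then for this
$\lambda$ we have $f_j=-Jv_j/\Omega$, while $\psi$ and the other $f_i$ are
those of the system without particle $j$.
\end{enumerate}
\end{theorem}

\begin{proof}
We use the coordinates
$\xi_i=(EX_i,\,v_i^\perp/E,\,v_i^\parallel/\sqrt E)$, and we regard each
$\lambda_k$ as one more component of $\xi$. The only non-zero brackets among
$X,v$ are $\{X^1,X^2\}=-1/\Omega$, $\{v^1,v^2\}=\Omega$ and $\{X^3,v^3\}=1$. So
the Poisson matrix $\Lambda$ in the variables $\xi$ is constant and block
diagonal, with blocks of norm at most $\sqrt E$. The flow $T^s_K$ of $K$ acts
by a rotation in each block.

Let $D_a$ be the complex $a$-neighbourhood, in the norm $\max_i|\xi_i|$, of the
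$K$-orbit of the given point. For a function $B$ on $D_a$ put
\[
|B|_a=\sup_{D_a}\max_i|\nabla_{\xi_i}B| .
\]
Cauchy's estimate, applied to $\nabla B$ along complex lines, bounds the
Hessian $B''$ on $D_{a-d}$ by $|B|_a/d$ as an operator on $\ell^\infty$. Since
$\nabla\{B,\chi\}=B''\Lambda\nabla\chi-\chi''\Lambda\nabla B$, we get
\begin{equation}\label{bracket}
|\{B,\chi\}|_{a-d}\le 2\sqrt E\,|B|_a|\chi|_a/d .
\end{equation}
Suppose that $\sqrt E|\chi|_a\le d/2$ and $|s|\le1$. Then the flow $T^s_\chi$
moves points of $D_{a-2d}$ by at most $\sqrt E|\chi|_a$. By the variational
equation, its transposed Jacobian has norm at most
$\exp(\sqrt E|\chi|_a/d)\le2$ on $\ell^\infty$. None of these bounds involves
$N$.

Write $H=K+G_0+R_0$, where $G_0=K_\parallel+V(X,\lambda)$ and
$R_0=V(x,\lambda)-V(X,\lambda)$, and let $a_0=\rho/2$. On $D_{a_0}$ we have
$E(x_i-X_i)=-E^{-1/2}J(v_i^\perp/E)=O(E^{-1/2})$. The hypotheses and Cauchy's
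estimate therefore give
\[
\{G_0,K\}=0,\qquad |G_0|_{a_0}\lesssim E,\qquad |R_0|_{a_0}\lesssim\sqrt E .
\]
Define
\[
\langle B\rangle=\frac1\tau\int_0^\tau B\circ T_K^s\,ds,\qquad
\mathcal SB=\frac1\tau\int_0^\tau s\,(B-\langle B\rangle)\circ T^s_K\,ds .
\]
Then $\{\mathcal SB,K\}=B-\langle B\rangle$ and $|\mathcal SB|_a\le\tau|B|_a$.
Given $G_k$ and $R_k$, take $\chi_k=\mathcal SR_k$. Taylor's formula gives
$(K+G_k+R_k)\circ T^1_{\chi_k}=K+G_{k+1}+R_{k+1}$, with
$G_{k+1}=G_k+\langle R_k\rangle$ and
\[
R_{k+1}=\int_0^1\{G_k+sR_k+(1-s)\langle R_k\rangle,\chi_k\}\circ T^s_{\chi_k}\,ds .
\]
As long as $|G_k|_a\lesssim E$, $|R_k|_a\lesssim\sqrt E$ and $d\ge1/E$, the
preceding estimates apply and yield
\[
|R_{k+1}|_{a-2d}\lesssim\frac{E^{3/2}}{\Omega d}|R_k|_a=\frac{|R_k|_a}{Ed}.
\]
Take $d=a_0/16$ in the first step. In the later steps take $d=C_1/E$, with
$C_1$ so large that the remainder is halved. By induction we can make
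$n=\lfloor c_1E\rfloor$ steps, for a small $c_1>0$, while keeping
$a\ge3a_0/4$, and we obtain
\[
|G_k|_{3a_0/4}\lesssim E,\qquad |R_k|_{3a_0/4}\lesssim 2^{-k}E^{-1/2}
\qquad(1\le k\le n).
\]
The Poisson map $\Psi=T^1_{\chi_0}\circ\dots\circ T^1_{\chi_{n-1}}$ satisfies
$H\circ\Psi=K+G_n+R_n$. Both $\Psi$ and its inverse, which is defined on
$D_{a_0/4}$, move points by $O(E^{-3/2})$ and have bounded transposed Jacobians
on $\ell^\infty$.

Set $\psi=K\circ\Psi^{-1}-K$. Each $v_i^\perp$ is moved by $O(E^{-1/2})$, which
gives the first bound in (a). Moreover
\[
\psi=\sum_{k<n}\int_0^1(R_k-\langle R_k\rangle)\circ T^{-s}_{\chi_k}\circ
T^{-1}_{\chi_{k-1}}\circ\dots\circ T^{-1}_{\chi_0}\,ds ,
\]
so that $|\psi-(R_0-\langle R_0\rangle)|_{a_0/4}\lesssim E^{-1/2}$. The
function $R_0-\langle R_0\rangle$ has norm $O(\sqrt E)$ and does not depend on
$v^\parallel$. Returning to $(x,v)$ gives the rest of (a). Next,
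$r=\{K,R_n\}\circ\Psi^{-1}$ is $O(N\Omega2^{-n})$ on $D_{a_0/4}$, and Cauchy's
estimate gives the bound on its gradient.

To construct $f$, let $w_i=x_i\circ\Psi-X_i$ and $w^0=w-\langle w\rangle$. As
$\{X_i,K\}=0$, we have
\[
\big(\nabla_{v_i}(K+\psi)\big)\circ\Psi=\{x_i\circ\Psi,K\}=\{w_i^0,K\}.
\]
Put $w^{k+1}=-\mathcal S\{w^k,G_n\}$ and $f\circ\Psi=\sum_{k<n}w^k$. The
bracket with $G_n$ commutes with averaging, so the sum telescopes:
\begin{equation}\label{neumann}
\{f\circ\Psi,K+G_n\}=\{w^0,K\}+\{w^{n-1},G_n\}.
\end{equation}
Measure a family $w=(w_i)$ by
\[
\sup_{D_a}\max_i|w_i|+\sup_{\max|b_i|\le1}\Big|\sum_ib_i\cdot w_i\Big|_a ,
\]
where the $b_i$ are constant vectors. This norm of $w^0$ is bounded. By
Cauchy's estimate and (\ref{bracket}), each step halves the norm at the cost of
reducing $a$ by $C/E$. For small $c_1$ we stay within $a\ge a_0/2$. The last
term in (\ref{neumann}) and $\{f\circ\Psi,R_n\}$ are then exponentially small,
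which completes (b).

The first part of the norm bounds the Jacobian of $f$ on $\ell^\infty$, by
Cauchy's estimate, and the second part bounds it on $\ell^1$. The Hessian of
$\psi$ is bounded on $\ell^\infty$ and is symmetric. Interpolation gives (c).
In the situation of (d), particle $j$ enters $G_k$ only through
$(v_j^\parallel)^2/2$ and does not enter $R_k$, by induction on $k$. This gives
(d).
\end{proof}

We fix $A,\rho$, and hence $n$, so as to cover all the applications below. The
formulas for $\psi$ and $f$ do not refer to the base point. They therefore
define single analytic functions near the set of all points that satisfy the
hypotheses.

\subsection{Extension to Coulomb interactions}\label{coulomb}

Let $\ell=e^{\delta E}$, where $\delta\in(0,1]$ is a small constant that will
be chosen last. We call the torus \emph{small} if $L\le\ell^4$, and
\emph{large} otherwise. On a small torus put $u=g$ and $g^{\rm f}=0$. On a
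large torus use Ewald's splitting $g=u+g^{\rm f}+{\rm const}$, where $u$ is the
periodic sum of ${\rm erfc}(|x|/\ell)/|x|$ and
\begin{equation}\label{gfar}
g^{\rm f}(x)=\frac{4\pi}{L^3}\sum_{k\ne0}|k|^{-2}e^{-\ell^2|k|^2/4}e^{ik\cdot x}.
\end{equation}
The force splits accordingly as $F_i=\Fn_i+\Ff_i$. For complex $w$ with
$|w|\le c\min(|x|,1)$, and for $k=0,1,2$,
\begin{equation}\label{ubound}
|\nabla^ku(x+w)|\lesssim|x|^{-1-k}\quad\text{(small torus)},\qquad
|\nabla^ku(x+w)|\lesssim|x|^{-1-k}e^{-|x|/\ell}\quad\text{(large torus)}.
\end{equation}
The first bound follows by scaling from the case $L=1$.

We apply theorem \ref{nf} to $V=\sum_{i<j}e_ie_ju(x_i-x_j)$, where the sum runs
over some set of particles. On a small torus $e_i=1$ and there are no
parameters. On a large torus $e_i\in[0,1]$, and the parameters are
$\lambda_i=\ell^2E^2e_i$. Call a state \emph{$A$-admissible} if, for all $i$ in
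the set,
\begin{equation}\label{adm}
|v_i|^2\le AE,\qquad \sum_{j\ne i}|x_i-x_j|^{-3}\le AE^3,\qquad
|\nabla_{x_i}V|\le AE^2 .
\end{equation}
Such a state satisfies the hypotheses of theorem \ref{nf}, with constants that
depend only on $A$. Indeed, all distances are at least $A^{-1/3}/E$, so by
(\ref{ubound}) complex displacements of size $\rho/E$ change each force by
$O(E^2)$. The dependence on $\lambda$ is controlled by
$\sum_j|u(x_i-x_j)|\lesssim\ell^2E^3$ and
$\sum_j|\nabla u(x_i-x_j)|\lesssim\ell E^3$.

The admissible set is far from convex, so the next lemma does not follow
directly from the gradient bounds.

\begin{lemma}\label{lip}
On a small torus, any two $A$-admissible states $z,z'$ satisfy
\[
|\psi(z)-\psi(z')|\lesssim\sqrt E\sum_id_i,\qquad
d_i=E|x_i-x_i'|+|v_i-v_i'|/\sqrt E .
\]
\end{lemma}

\begin{proof}
Let $I=\{i:d_i>\rho_1\}$, with $\rho_1$ small in terms of $A$. Starting from
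$z$, move the particles outside $I$ along straight lines to their states in
$z'$, and call the result $z''$. The whole segment is admissible with a larger
constant, so theorem \ref{nf}(a) bounds $\psi(z)-\psi(z'')$ as required.

If $I$ is not empty, form a system which contains the common particles
$x_{I^c}$ and both versions $x_I$, $x_I'$ of the others. Give it the potential
\[
V=(1-s)\,U(x_{I^c},x_I)+s\,U(x_{I^c},x_I')-sC_0,\qquad s=\lambda/d,\qquad
d=\sum_{i\in I}(1+E|x_i-x'_i|),
\]
where the constant $C_0$ makes $\partial_sV$ vanish at the given positions. For
$s$ near $[0,1]$ the forces are $O(E^2)$ on the complex neighbourhood of
theorem \ref{nf}. On this neighbourhood, (\ref{ubound}) shows that the forces
exerted on a common particle $j$ by the two versions of particle $i$ differ by
at most
\[
C\big(|x_i-x_i'|+E^{-1}\big)\big(|x_j-x_i|^{-3}+|x_j-x_i'|^{-3}\big).
\]
Sum this over $j$ and $i$, and add the forces on the doubled particles. We find
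that the spatial gradient of $\partial_sV$ has $\ell^1$ norm $O(E^2d)$. Hence
$|\partial_sV|\lesssim Ed$, that is, $|\partial_\lambda V|\lesssim E$. Theorem
\ref{nf}(a) now gives $|\partial_s\psi|\lesssim\sqrt E\,d$ for $0\le s\le1$. By
(d), the values of $\psi$ at $s=0$ and $s=1$ are $\psi(z'')$ and $\psi(z')$.
Finally, $d\lesssim\sum_{i\in I}d_i$.
\end{proof}

\section{Plasmas with two temperatures}\label{twotemp}

\subsection{The probability of a violent collision}

Put
\[
k_{ij}=|x_i-x_j|^{-3}e^{-|x_i-x_j|/\ell^4},\qquad m_i=\sum_{j\ne i}k_{ij},
\]
and call particle $i$ \emph{regular} if
\[
|v_i|^2\le E,\qquad m_i\le A_0E^3,\qquad |\Fn_i|\le A_0E^2 ,
\]
where $A_0$ is a sufficiently large absolute constant. For a family $(h_i)$ of
random variables write $\|h\|_p=(N^{-1}\Ex\sum_i|h_i|^p)^{1/p}$. In the
appendix we show that, under $\mu$, the far potential
$\phi^{\rm f}(y)=\sum_jg^{\rm f}(y-x_j)$ satisfies
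\begin{equation}\label{screen}
\Big\|\sup_{|y-x_i|\le1}|\nabla^k\phi^{\rm f}(y)|\Big\|_p\le C_p\,\ell^{-k}
\qquad(k=1,2,\ p<\infty).
\end{equation}
The first step of the next proof is the isotropic averaging argument of Thoma
\cite{thoma}.

\begin{lemma}\label{tails}
Consider the probability measure proportional to
$e^{-W}\mu_{\beta_\perp,\beta}$, where $W$ is Lipschitz with constant
$ME^{3/2}$ in each $x_i$ and constant $M$ in each $v_i$, for a fixed $M$. On a
small torus, each particle is regular except with probability $e^{-c_0E}$,
where $c_0>0$ does not depend on $\delta$. On a large torus, under $\mu$, the
same holds with $e^{-c_0E}+C_p\ell^{-p}$ for every $p$. In both cases
$\|m\|_p\le C_pE$ under $\mu$.
\end{lemma}

\begin{proof}
The conditional law of $v_i$ is a Gaussian multiplied by the exponential of an
$M$-Lipschitz function. This gives the bound for $|v_i|$.

The conditional density $q$ of $x_i$ is proportional to
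$\exp(-\beta\sum_{j\ne i}g(x_i-x_j)-W)$. Put
\[
w_i(a)=\sum_{j\ne i}\big(|x_i-x_j|^{-1}-a^{-1}\big)_+ .
\]
By Newton's theorem, the mean of $\sum_{j\ne i}g(\cdot-x_j)$ over the sphere of
radius $a$ about $x_i$ exceeds its value at $x_i$ by at most
$2\pi a^2/3-w_i(a)$. By Jensen's inequality, the mean of $q$ over this sphere
is at least $q(x_i)\exp(\beta w_i(a)-3\beta a^2-ME^{3/2}a)$. Integrating over
$x_i$ gives
\begin{equation}\label{iso}
\Ex\,e^{\beta w_i(a)}\le\exp\big(3\beta a^2+ME^{3/2}a\big).
\end{equation}
At most $aw_i(a)$ other particles lie within distance $a/2$ of $x_i$. So, for
any $a_*>0$,
\begin{equation}\label{dyadic}
m_i\le\big(2w_i(a_*)\big)^3+64\sum_{a=2a_*,4a_*,\dots}a^{-2}w_i(a)\,e^{-a/4\ell^4}.
\end{equation}
For $M=0$ and $a_*=1$ this gives $\|m\|_p\le C_p\log\ell\le C_pE$. Now take
$a_*=1/E$. By (\ref{iso}), except with probability $O(e^{-\beta E}\log E)$, we
have $w_i(a)\le E+4a^2+ME^{3/2}a/\beta$ for all $a=a_*,2a_*,\dots$. Then
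(\ref{dyadic}) gives $m_i\le A'E^3$ for large $E$, with an absolute constant
$A'$.

Suppose that $m_i\le A'E^3$, and that $|\nabla\phi^{\rm f}|\le1$ on the unit
ball about $x_i$. By (\ref{screen}), the second condition fails with
probability at most $C_p\ell^{-p}$. Let $\omega$ be one of the six signed
coordinate vectors, and let $a=c'/E$ with $c'$ small in terms of $A'$. By
(\ref{ubound}), moving $x_i$ by $a\omega$ changes $U$ by at most
$-a\Fn_i\cdot\omega+Ca^2m_i+Ca$, and it changes $W$ by $O(M\sqrt E)$. If in
addition $\Fn_i\cdot\omega\ge A_0E^2/2$, it follows that
$q(x_i+a\omega)\ge e^{\beta E}q(x_i)$. Integrating over $x_i$ shows that this
event has probability at most $e^{-\beta E}$.
\end{proof}

\subsection{Preservation of a temperature difference}

We write $\nu_t$ for the image of a measure $\nu$ under the flow of
(\ref{eom}), and $S(\nu|\nu')=\int\log(d\nu/d\nu')\,d\nu$ for the relative
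entropy.

\begin{theorem}\label{thmB}
Let $\beta_\perp,\beta>0$. There are $c,C,\Omega_0>0$ with the following
property. For $\Omega\ge\Omega_0$ and $2\le N\le\exp(c\Omega^{2/5})$ there is a
probability measure $\nu$ with a smooth density such that
\[
S(\nu|\mu_{\beta_\perp,\beta})\le CN\Omega^{-1/5},\qquad
\|\nu_t-\nu\|_{\rm TV}\le|t|\exp(-c\Omega^{2/5})\quad\text{for all }t.
\]
\end{theorem}

\begin{proof}
If $c\le12\delta$ the torus is small. Let
$\kappa(x)=\big(\sum_{k=1}^3(L/\pi)^2\sin^2(\pi x^k/L)\big)^{-3/2}$, which is
comparable to $|x|^{-3}$ and smooth for $x\ne0$. Put
\[
\theta=\prod_i\vartheta\Big(\frac{|v_i|^2}{E}
+\sum_{j\ne i}\frac{\kappa(x_i-x_j)}{E^3}+\frac{|F_i|^2}{E^4}\Big),
\]
where $\vartheta$ is smooth and compactly supported, $0\le\vartheta\le1$, and
$\vartheta=1$ on a long interval $[0,A_1]$. We choose $A_1$ so that $\theta=1$
near the set $\mathcal G$ on which all particles are regular. The support of
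$\theta$ is admissible. With $\gamma=\beta_\perp-\beta$, define
\[
\nu\propto\theta\,e^{-\beta H-\gamma(K+\psi)}\,dx\,dv
\propto\theta\,e^{-\gamma\psi}\mu_{\beta_\perp,\beta}.
\]

We must show that $\nu$ does not concentrate near the cutoff. This needs an
argument because $\psi$ grows with $N$. By lemma \ref{lip} and McShane's
formula \cite{mcshane},
\[
\tilde\psi(z)=\inf_{z'\in{\rm supp}\,\theta}\Big(\psi(z')+C\sqrt E\sum_id_i(z,z')\Big)
\]
extends $\psi$ to the whole phase space, and $W=\gamma\tilde\psi$ satisfies the
hypothesis of lemma \ref{tails}. Let $\tilde\nu$ be the corresponding measure.
Then $\tilde\nu(\mathcal G^c)\le Ne^{-c_0E}$ and $\nu\propto\theta\tilde\nu$.

The density $\varrho$ of $\nu$ satisfies
$\|\nu_t-\nu\|_{\rm TV}\le|t|\int|\{\varrho,H\}|$. We have
$|\{\theta,H\}|\le N\Omega^C$, and this bracket vanishes on $\mathcal G$. By
theorem \ref{nf}(b),
\begin{equation}\label{tv}
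\int|\{\varrho,H\}|\le
\frac{N\Omega^C\tilde\nu(\mathcal G^c)+|\gamma|\sup|r|}{\tilde\nu(\mathcal G)}
\le\ell^Ce^{-c_2E},
\end{equation}
where $C$ and $c_2>0$ do not depend on $\delta$. For small $\delta$ this proves
the second claim.

For the first claim, Jensen's inequality on $\mathcal G$ gives
\[
S(\nu|\mu_{\beta_\perp,\beta})\le|\gamma|\,\Ex_\nu|\psi|
+|\gamma|\,\Ex_{\mu_{\beta_\perp,\beta}}\big(|\psi|\,\big|\,\mathcal G\big)
-\log\mu_{\beta_\perp,\beta}(\mathcal G)
\lesssim E^{-1/2}(N+\Ex_\nu K),
\]
by theorem \ref{nf}(a) and lemma \ref{tails}. Now use the entropy inequality
\begin{equation}\label{entropy}
\Ex_\nu B\le S(\nu|\nu')+\log\Ex_{\nu'}e^B .
\end{equation}
With $B=\beta_\perp K/2$ it gives
$\Ex_\nu K\lesssim S(\nu|\mu_{\beta_\perp,\beta})+N$, and the claim follows.
\end{proof}

\begin{corollary}
In theorem \ref{thmB} the constant $c$ can be chosen so that, for
$|t|\le\exp(c\Omega^{2/5})$,
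\[
|\Ex_{\nu_t}T_\perp-1/\beta_\perp|+|\Ex_{\nu_t}T_\parallel-1/\beta|\le C\Omega^{-1/10}.
\]
\end{corollary}

\begin{proof}
For $t=0$, apply (\ref{entropy}) to $B=\pm\Omega^{-1/10}(K-N/\beta_\perp)$, for
which the logarithm is $O(N\Omega^{-1/5})$. Argue in the same way for
$K_\parallel$. On trajectories that start in the support of $\theta$, the
kinetic energy is at most $\ell^C$ by energy conservation. So (\ref{tv})
extends the bound to the stated times when $\delta$ is small.
\end{proof}

This answers the first question, with no restriction on the two temperatures.

\section{The thermodynamic limit}\label{limit}

In a larger plasma, violent collisions are taking place somewhere at every
instant. We therefore apply the normal form in separate blocks. In this section
all expectations refer to $\mu$, and a dot denotes the derivative along
(\ref{eom}). Since $e^{-\beta H}\{B,H\}=-\beta^{-1}\{B,e^{-\beta H}\}$,
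integration by parts gives the classical Kubo--Martin--Schwinger identity
\begin{equation}\label{kms}
\Ex\,(A\dot B)=\beta^{-1}\,\Ex\,\{B,A\},
\end{equation}
familiar from Mermin's work \cite{mermin}. It holds whenever $A$, $B$ and their
first derivatives grow at most polynomially in the velocities and the inverse
distances.

\subsection{Division into blocks}

Divide a large torus into equal cubes $Q_\alpha$ with side between $\ell^4$ and
$2\ell^4$. Choose smooth functions $\zeta_\alpha$ and $\zeta'_\alpha$, with
values in $[0,1]$ and supported inside $Q_\alpha$, whose derivatives of order
$k\le2$ are $O(\ell^{-3k})$. We require that $\zeta_\alpha=1$ at distance more
than $\ell^3$ from the faces, and that $\zeta_\alpha'=1$ near the support of
$\zeta_\alpha$. A small torus is a single block, with $\zeta=\zeta'=1$. Put
\[
F_i^\alpha=-\sum_{j\ne i}\zeta_\alpha(x_i)\zeta_\alpha(x_j)\nabla u(x_i-x_j),
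\qquad \Fb_i=\sum_\alpha F_i^\alpha ,
\]
\[
\theta_\alpha=\prod_i\vartheta\Big(\zeta'_\alpha(x_i)\Big[\frac{|v_i|^2}{E}
+\sum_{j\ne i}\frac{\zeta_\alpha'(x_j)\kappa(x_i-x_j)}{E^3}
+\frac{|F^\alpha_i|^2}{E^4}\Big]\Big).
\]
On the support of $\theta_\alpha$, the particles with $\zeta'_\alpha(x_i)=1$
form an admissible system with charges $e_i=\zeta_\alpha(x_i)$. Let
$\psi_\alpha$, $f^\alpha_i$ and $r_\alpha$ be the functions of theorem
\ref{nf}, evaluated at these charges, and put $f_i^\alpha=-Jv_i/\Omega$ for the
other particles. Define
\[
\Phi=K+\sum_\alpha\theta_\alpha\psi_\alpha,\qquad
f_i=-Jv_i/\Omega+\sum_\alpha\theta_\alpha\big(f_i^\alpha+Jv_i/\Omega\big).
\]
By theorem \ref{nf}(d), these functions remain smooth when particles enter or
leave a block. Write
\[
DB=\{B,\Phi\},\qquad Y_i=Dx_i=\nabla_{v_i}\Phi .
\]
The Jacobians of $(Y_i)$ and $(f_i)$ do not couple different blocks. Let
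$\sigma_i$ be the sum of $|Y_i|$, $|DY_i|$, $|f_i|$, and the $\ell^1$ and
$\ell^\infty$ operator norms of these two Jacobians on the block containing
$x_i$.

Let $\mathcal G_\alpha$ be the event that all particles in $Q_\alpha$ are
regular. By (\ref{ubound}),
\begin{equation}\label{mismatch}
|F_i^\alpha-\zeta_\alpha(x_i)^2\Fn_i|\lesssim m_i/\ell .
\end{equation}
Hence $\theta_\alpha=1$ near $\mathcal G_\alpha$ if $A_1$ is large, and on
$\mathcal G_\alpha$ we have $\sigma_i\le\Omega^C$ for the particles of the
block.

The complement of $\mathcal G_\alpha$ is negligible, in the following sense.
The functions $\theta_\alpha\psi_\alpha$ with two derivatives, and
$\theta_\alpha f_i^\alpha$ with one derivative, are bounded by
$(\ell M_\alpha)^C$, where
\[
M_\alpha=1+\sum_{x_i\in Q_\alpha}\big(1+|v_i|+m_i+|\Ff_i|\big).
\]
The same is true of $\sigma_i$ and of the forces on the particles of the block.
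The number of these particles is $O(1+\ell^{12}m_i)$ for each of them. So
translation invariance, lemma \ref{tails} and (\ref{screen}) give
\[
\Ex M_\alpha^p\le\ell^{Cp},\qquad
\mu(\mathcal G_\alpha^c)\lesssim\ell^{12}\big(e^{-c_0E}+C_{p'}\ell^{-p'}\big)
\quad\text{for all }p,p'.
\]
By the Cauchy--Schwarz inequality, the events $\mathcal G_\alpha^c$ therefore
contribute at most $1/\ell$ to the norm $\|\cdot\|_p$ of any quantity bounded
by $(\ell M_\alpha)^C$, provided that $\delta$ is small. We use this for
finitely many $p$ and $C$, and fix $\delta$ accordingly.

\begin{lemma}\label{errors}
We have $\|\sigma\|_{32}\le\Omega^C$ and
\[
\|F-\Fb\|_4+\|D(\Fn-\Fb)\|_4+\|\dot f-Y\|_4\le\Omega^C\ell^{-1/8}.
\]
\end{lemma}

\begin{proof}
The bound on $\sigma$, and likewise $\|\Fn\|_8\lesssim E^2$, follow from the
preceding discussion. Let $\mathbf 1_i$ indicate that
$\sum_\alpha\zeta_\alpha(x_i)\ne1$. This confines $x_i$ to a fraction
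$O(1/\ell)$ of the torus, so $\|\mathbf 1\|_8\lesssim\ell^{-1/8}$. By
(\ref{mismatch}),
\[
|F_i-\Fb_i|\lesssim\mathbf 1_i|\Fn_i|+m_i/\ell+|\Ff_i| ,
\]
which bounds the first term.

Next, $\Fn_i-\Fb_i=-\sum_j(1-e_{ij})\nabla u(x_i-x_j)$, with
$e_{ij}=\sum_\alpha\zeta_\alpha(x_i)\zeta_\alpha(x_j)$. This vanishes on a
small torus. On a large torus $1-e_{ij}\le\mathbf 1_i+C|x_i-x_j|/\ell^3$, and
(\ref{ubound}) gives
\[
|D(\Fn_i-\Fb_i)|\lesssim(\mathbf 1_i+1/\ell)\sum_jk_{ij}(\sigma_i+\sigma_j).
\]
By H\"older's inequality and the symmetry of $k_{ij}$,
\[
\sum_i\Big(\sum_jk_{ij}\sigma_j\Big)^8\le\sum_{i,j}k_{ij}m_i^7\sigma_j^8
\le\sum_i\big(m_i^{15}+m_i\sigma_i^{16}\big).
\]
This bounds the second term.

Finally, on $\mathcal G_\alpha$, theorem \ref{nf}(b) gives for the particles of
the block
\[
\dot f_i-Y_i=\sum_j\big((F_j-\Fb_j)\cdot\nabla_{v_j}\big)f_i
+\sum_j\dot\lambda_j\,\partial_{\lambda_j}f^\alpha_i+O(e^{-cE}),
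\]
where $\dot\lambda_j=\ell^2E^2\,v_j\cdot\nabla\zeta_\alpha(x_j)=O(\Omega/\ell)$.
The $\ell^4$ bound of theorem \ref{nf}(c) completes the proof.
\end{proof}

\subsection{Long plasma waves}

The far force is small by (\ref{screen}). Its response to a displacement of all
the particles need not be small, since long waves oscillate at the plasma
frequency. We must show that the particular displacement $(Y_i)$ has almost no
long-wave component. The reason is that $Y_i$ is nearly a time derivative.

\begin{lemma}\label{waves}
We have
\[
\Ex\,\Big|\sum_{i,j}Y_i\cdot\nabla^2g^{\rm f}(x_i-x_j)\,Y_j\Big|\le N\Omega^C\ell^{-1/4}.
\]
\end{lemma}

\begin{proof}
We may assume that the torus is large. Let $\Gamma$ be the periodic Gaussian
with Fourier transform $e^{-\ell^2|k|^2/8}$, and put
\[
Z(y)=\sum_iY_i\,\Gamma(y-x_i),\qquad P(y)=\sum_if_i\,\Gamma(y-x_i).
\]
By (\ref{gfar}) and Parseval's identity, the modulus of the sum in the lemma is
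at most $4\pi\int_\T|Z|^2dy$. We have $Z=\dot P+Z_1$, where
\[
Z_1=\sum_i(Y_i-\dot f_i)\,\Gamma(y-x_i)+\sum_if_i\,v_i\cdot\nabla\Gamma(y-x_i).
\]
Therefore $|Z|^2\le2Z\cdot\dot P+|Z_1|^2$. Both $\Gamma$ and $\ell\nabla\Gamma$
are bounded by $C\ell^{-3}e^{-|x|/\ell}$. For any kernel $\Gamma_1$ with this
bound, expanding the square gives
\[
\int_\T\Big|\sum_ih_i\,\Gamma_1(y-x_i)\Big|^2dy\lesssim\sum_i|h_i|^2(1+m_i).
\]
Lemma \ref{errors} then shows that $\Ex\int|Z_1|^2\le N\Omega^C\ell^{-1/4}$.

By (\ref{kms}), $|\Ex\,Z\cdot\dot P|\lesssim\Omega\,\Ex(|\nabla Z|^2+|\nabla P|^2)$,
where the gradients are taken in phase space at fixed $y$. The Jacobians of $Y$
and $f$ are block diagonal, and their $\ell^2$ norms on the block of $x_i$ are
at most $\sigma_i$. Hence
\[
|\nabla Z|^2+|\nabla P|^2\lesssim\sum_i\sigma_i^2\,\big(\Gamma^2+|\nabla\Gamma|^2\big)(y-x_i).
\]
The integral of the right-hand side over $y$ is
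$O(\ell^{-3}\sum_i\sigma_i^2)$.
\end{proof}

\subsection{Preservation of the cyclotron energy}

We can now answer the second question.

\begin{theorem}\label{thmA}
Let $\beta>0$. There are $c,C,\Omega_0>0$ with the following property. For
$\Omega\ge\Omega_0$ and every $N\ge2$ there is a smooth function $\Phi$,
symmetric in the particles, such that
\begin{equation}\label{close}
|\Phi-K|\le C\Omega^{-1/5}(N+K),\quad
\|\nabla_{v_i}(\Phi-K)\|_2\le C\Omega^{-1/5},\quad
\|\nabla_{x_i}\Phi\|_2\le C\Omega^{3/5},
\end{equation}
and, for all $t$,
\begin{equation}\label{main}
\big(\Ex\,|\Phi(t)-\Phi(0)|^2\big)^{1/2}\le\sqrt N\,|t|\exp(-c\Omega^{2/5}).
\end{equation}
\end{theorem}

\begin{proof}
The bounds (\ref{close}) follow from theorem \ref{nf}(a), since the events
$\mathcal G_\alpha^c$ are negligible. As $\mu$ is invariant, (\ref{main})
follows from a bound on $\Ex\dot\Phi^2$. By (\ref{kms}),
\[
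\Ex\,\dot\Phi^2=-\beta^{-1}\,\Ex\,D\dot\Phi .
\]
The right-hand side is a first moment, so we need no information on
correlations between distant blocks. Write
\[
\dot\Phi=\sum_\alpha B_\alpha+\sum_iY_i\cdot(F_i-\Fb_i),
\]
where $B_\alpha$ is the derivative of $K+\theta_\alpha\psi_\alpha$ along
(\ref{eom}) with $F$ replaced by $F^\alpha$. The function $B_\alpha$ depends
only on the particles in $Q_\alpha$, and near $\mathcal G_\alpha$ it equals
$r_\alpha+\sum_j\dot\lambda_j\partial_{\lambda_j}\psi_\alpha$. There
$\dot\lambda_j$ and $D\dot\lambda_j$ are at most $\Omega^C/\ell$. Theorem
\ref{nf} therefore gives
\[
\sum_\alpha\Ex|DB_\alpha|\le N\Omega^C/\ell .
\]
Applying $D$ to the other sum gives
\begin{align*}
&\sum_iDY_i\cdot(F_i-\Fb_i)+\sum_iY_i\cdot D(\Fn_i-\Fb_i)\\
&\qquad-\sum_iY_i\cdot\nabla^2\phi^{\rm f}(x_i)\,Y_i
+\sum_{i,j}Y_i\cdot\nabla^2g^{\rm f}(x_i-x_j)\,Y_j .
\end{align*}
The first two terms are bounded by lemma \ref{errors}, the third by
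(\ref{screen}), and the fourth by lemma \ref{waves}. Altogether
$\Ex\dot\Phi^2\le N\Omega^C\ell^{-1/8}$. Since
$\ell=\exp(\delta\Omega^{2/5})$, this proves (\ref{main}).
\end{proof}

The thermal fluctuations of $K$ have size $\sqrt N/\beta$, so (\ref{main})
holds on their scale. To draw a conclusion about the temperatures, consider the
states $\mu^\gamma\propto e^{-\gamma\Phi}\mu$. These are the two-temperature
states $\mu_{\beta+\gamma,\beta}$, with $K$ replaced by $\Phi$ in the
perturbation.

\begin{corollary}\label{response}
Let $\Theta=N(T_\perp-T_\parallel)$, and define the linear response
\[
\mathcal R(t)=-\frac{\beta^2}{N}\,\frac{d}{d\gamma}\Big|_{\gamma=0}\Ex_{\mu^\gamma}\Theta(t).
\]
Then, uniformly in $N$,
\[
\mathcal R(0)=1+O(\Omega^{-1/5}),\qquad
|\mathcal R(t)-\mathcal R(0)|\le C|t|\exp(-c\Omega^{2/5}).
\]
Moreover $\Ex|\Phi-h(H)|^2\ge cN$ for every function $h$.
\end{corollary}

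\begin{proof}
The velocities are independent isotropic Gaussians. Hence
$\Theta=K-2K_\parallel$ has conditional mean zero given $x$ and $H$, and
\[
\Ex\,\Theta^2=3N/\beta^2,\qquad \Ex\,\Theta K=N/\beta^2 .
\]
By the Gaussian Poincar\'e inequality in $v$ and (\ref{close}), the function
$\Phi-K$ lies within $C\sqrt N\Omega^{-1/5}$ of a function of $x$ in
$L^2(\mu)$. So $\Ex\,\Theta\Phi=N\beta^{-2}(1+O(\Omega^{-1/5}))$. By invariance
of $\mu$,
\[
\mathcal R(t)=\beta^2N^{-1}\,\Ex\,\Theta(0)\Phi(-t),
\]
and the first two claims follow from (\ref{main}). The last one follows from
$\Ex\,\Theta(\Phi-h(H))=\Ex\,\Theta\Phi$ and the Cauchy--Schwarz inequality.
\end{proof}

In kinetic theory the response decays exponentially, at a multiple of the
equipartition rate. Corollary \ref{response} bounds any such rate by
$C\exp(-c\Omega^{2/5})$. Its last assertion shows that the invariant is
distinct from the energy.

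\section{Summary and outlook}\label{summary}

We have constructed the many-particle adiabatic invariant of a strongly
magnetised Coulomb plasma. Its lifetime is at least $\exp(c\Omega^{2/5})$, at
every temperature and for every $N$. The exponent comes from the same balance
between rare and fast collisions as in \cite{oh}, but the proof does not assume
that collisions are binary or uncorrelated.

The results have three limitations. First, they bound the rate from above. We
do not prove that equipartition eventually occurs, and we do not recover the
constant in the exponent of \cite{oh}. Second, for $N>\exp(c\Omega^{2/5})$ we
treat only fluctuations and linear response. Third, our initial states contain
the correction $\psi$. To replace $\Phi$ by $K$ in corollary \ref{response}, it
would suffice to show that $\Ex(\Phi-K\,|\,x)$ has variance $o(N)$ as
$\Omega\to\infty$, uniformly in $N$. This is a question about the equilibrium
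state alone, and we leave it open.

\section*{Appendix. Moments of the electrostatic potential}

We prove (\ref{screen}) on a large torus. The tools are Onsager's smearing of
charges, as in \cite{ln}, and Widom's insertion identity \cite{widom}. We also
use (\ref{iso}), whose proof did not rely on (\ref{screen}). Put
\[
\phi(y)=\sum_jg(y-x_j),\qquad \phi_i=\sum_{j\ne i}g(x_i-x_j),
\]
and let $b_a$ be the uniform probability density on the ball of radius $a$. The
subscripts $\pm$ denote positive and negative parts.

By Newton's theorem, $g*b_2$ and $g*b_1*b_1$ are at most $g+C/L^3$. Both are
bounded at the origin, and the second is positive definite. It follows that the
energy $U_n$ of $n\le N+1$ particles satisfies $U_n\ge-Cn$.

Let $Z_n=L^{-3n}\int_{\T^n}e^{-\beta U_n}$, and let $\Ex_n$ be the
corresponding expectation. Then
\[
\frac{Z_{n+1}}{Z_n}=\Ex_ne^{-\beta\phi(y)}\ge1,\qquad
\frac{Z_n}{Z_{n+1}}=\Ex_{n+1}e^{\beta\phi_1}
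\ge\exp\Big(\frac{2\beta\,\Ex_{n+1}U_{n+1}}{n+1}\Big)\ge c .
\]
Here we used translation invariance, Jensen's inequality, and the fact that $g$
has mean zero. Taking $n=N$ and $n=N-1$ gives
\begin{equation}\label{widomb}
\Ex\,e^{-\beta\phi(y)}\le C,\qquad \Ex\,e^{\beta\phi_i}\le1 .
\end{equation}

These inequalities bound the potential from below everywhere, and from above at
the particles. To transfer the upper bound to all points, let
$\bar\phi=\phi*b_1$ and $\bar n(y)=\sum_ib_1(y-x_i)$. By (\ref{iso}) with
$a=4$, we have $\Ex\,\bar n(y)^2\le C$. Multiplying
$-\Delta\bar\phi=4\pi(\bar n-1)$ by $\bar\phi_+^p$ and integrating by parts
gives
\[
\int_\T\bar\phi_+^p\le\int_\T\bar\phi_+^p\,\bar n .
\]
For $|y-x_i|\le1$ we have
\[
\bar\phi(y)\le8\,(\phi_+*b_2)(x_i)=8\,(\phi*b_2)(x_i)+8\,(\phi_-*b_2)(x_i)
\le8\phi_i+C+27\,(\phi_-*b_3)(y).
\]
Translation invariance, (\ref{widomb}) and the Cauchy--Schwarz inequality now
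give $\Ex\,\bar\phi_+(y)^p\le C_p$. So $|\phi|*b_1=\bar\phi+2\phi_-*b_1$ has
bounded moments of every order.

Finally, $\phi^{\rm f}$ is the convolution of $\phi$ with a Gaussian of width
$\ell$. Hence
\[
h_k(y):=\sup_{|y'-y|\le2}|\nabla^k\phi^{\rm f}(y')|
\lesssim\ell^{-k}\int_{\mathbb R^3}\ell^{-3}e^{-|w|/\ell}\,(|\phi|*b_1)(y-w)\,dw ,
\]
and $\Ex\,h_k(y)^p\le C_p\ell^{-kp}$ for every $p$. The $p$-th power of the
left-hand side of (\ref{screen}) is at most $\Ex\,(\bar n(y)h_k(y)^p)$. One
more use of the Cauchy--Schwarz inequality proves (\ref{screen}).

\end{document}
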